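\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Sharp isoperimetry in graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Isoperimetric profile, F\o{}lner function, nilpotent group,
vertex-transitive graph, Brunn-Minkowski inequality}

\begin{abstract}
We study the isoperimetric problem, for vertex and for edge boundary, in
vertex-transitive graphs of polynomial growth.

We prove that if the degree of growth is $Q\geq2$, then the least boundary of
a set of $n$ vertices is $cn^{1-1/Q}$ up to an error with a power saving, where
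$c$ is an isoperimetric constant of the asymptotic cone. Nearly optimal sets
converge along subsequences to optimal sets in the cone. In contrast with
$\mathbb{Z}^{d}$, balls are not asymptotically optimal for vertex boundary
unless the graph is quasi-isometric to $\mathbb{Z}^{Q}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an infinite, connected, locally finite, vertex-transitive graph, for
example a Cayley graph. The \emph{vertex boundary} of a set $A$ of vertices
consists of the vertices outside $A$ which have a neighbor in $A$, and its
\emph{edge boundary} consists of the edges with exactly one end in $A$. We fix
either notion and denote it by $\partial A$.

\begin{defn}
The \emph{isoperimetric profile} of $X$ is
$I(n)=\min\{|\partial A|\,:\,|A|=n\}$. The \emph{F\o{}lner function}
$\mbox{\rm F\o l}(j)$ is the least size of a nonempty set $A$ with
$|\partial A|\leq|A|/j$.
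\end{defn}

Write $B_{r}$ for the ball of radius $r$ about a vertex $o$. We say that $X$
has \emph{polynomial growth} if $|B_{r}|$ is bounded by a polynomial in $r$. In
this case $|B_{r}|\asymp r^{Q}$ for an integer $Q$, the degree of growth
\cite{Gu,Gr,Tr}. For Cayley graphs much more is true. Pansu \cite{P83} proved
that $|B_{r}|/r^{Q}$ converges and that balls have a limit shape, and for
nilpotent groups Breuillard and Le Donne \cite{BL} obtained an error term with
a power saving.

The order of magnitude of the profile is also classical:
$I(n)\asymp n^{1-1/Q}$ \cite{CS,VSC}. The problem addressed here is whether the
finer results have isoperimetric counterparts. That is, does $I(n)/n^{1-1/Q}$
converge, and what do the optimal sets look like?

For Cayley graphs of $\mathbb{Z}^{d}$ this was settled by Ruzsa \cite{Ru} for
vertex boundary, where balls are asymptotically optimal, and by Barber and Erde
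\cite{BE} for edge boundary. The shape of nearly optimal sets was found in
\cite{BEKR}. There are related results for $\mathbb{Z}^{d}$-periodic Riemannian
metrics \cite{P99} and for quasicrystals \cite{DP}. These works compare the
problem with one in $\mathbb{R}^{d}$, which is solved by the Brunn-Minkowski
inequality. To our knowledge the existence of the limit was not known for any
group of polynomial growth which is not virtually abelian, including the
Heisenberg group. We prove it in general:

\begin{thm*}
Suppose $X$ has polynomial growth of degree $Q\geq2$. There are $c,\kappa>0$
such that
\[
I(n)=c\,n^{1-1/Q}+O(n^{1-1/Q-\kappa}).
\]
In particular $\mbox{\rm F\o l}(j)\sim(cj)^{Q}$.
\end{thm*}

The constant $c$ is the isoperimetric constant of an anisotropic perimeter on
the asymptotic cone of $X$. The integrand of this perimeter is computed from
$X$ by a finite-dimensional convex minimization (definition
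\ref{def:constant}). The cone also describes the optimal sets:

\begin{thm*}
Let $X$ be as above, and suppose that $|A_{n}|\to\infty$ and
$|\partial A_{n}|\sim I(|A_{n}|)$. After applying automorphisms and passing to
a subsequence, the sets $A_{n}$, rescaled to volume one, converge in measure to
a set of least perimeter in the asymptotic cone.
\end{thm*}

In view of Ruzsa's theorem one might expect this limit to be a ball. Our last
result shows that the optimality of balls is an abelian phenomenon. For the
Carnot-Carath\'eodory ball in the continuous Heisenberg group, non-optimality
was proved by Monti \cite{Mo}, who also pointed out the connection with the
Brunn-Minkowski inequality.

\begin{thm*}
Let $X$ be as above and let $\partial$ be the vertex boundary. If
$|\partial B_{r}|\sim I(|B_{r}|)$ then $X$ is quasi-isometric to
$\mathbb{Z}^{Q}$. If moreover $X$ is a Cayley graph, the group is virtually
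abelian.
\end{thm*}

The proofs replace each vertex by a cell of unit volume, so that an inequality
for Lebesgue measure can be applied to an almost invariant finite set. In
$\mathbb{Z}^{d}$ this device is used, with the Brunn-Minkowski inequality, in
\cite{Ru,Ho}. Two difficulties arise when the group is not abelian. The group
law of the cone approximates the true one only on bounded sets, and the
translations which preserve the boundary move distant points a long way. We
deal with both by cutting a set into pieces, and then averaging each piece over
very short translations. The variational formula for the perimeter is the usual
one in periodic homogenization (see \cite{P99}), and the argument that one
piece carries almost all of the volume is of the kind used in \cite{LR} to
produce isoperimetric sets in Carnot groups.

Section \ref{sec:thickening} sets up the comparison between the graph and its
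cone. The lower bound on $I(n)$ is proved in section \ref{sec:lower}, and the
upper bound and the limit shapes in section \ref{sec:upper}. Balls are treated
in section \ref{sec:balls}.

\section{\label{sec:thickening}Thickening in nilpotent groups}

From now on $X$ has polynomial growth of degree $Q\geq2$, and $q=Q/(Q-1)$. We
use the structure theorem in the following form \cite{Gr,Tr}:

\begin{thm*}
\emph{(Gromov, Trofimov)} There is a group $K$ of automorphisms of $X$ with
finite orbits, called \emph{blocks}, and a finitely generated torsion-free
nilpotent group $\Gamma$ which acts freely on the set of blocks, with finitely
many orbits. The action of each $\gamma\in\Gamma$ is induced by an automorphism
of $X$.
\end{thm*}

Indeed, Trofimov provides an invariant partition of $X$ into finite sets, on
which the automorphisms act as a finitely generated virtually nilpotent group
with finite stabilizers. One takes $K$ to be the kernel of this action, and
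$\Gamma$ a torsion-free nilpotent subgroup of finite index in the image. For a
Cayley graph of $G$ we may instead take $K$ trivial and $\Gamma$ of finite
index in $G$.

Let $b_{1},\ldots,b_{k}$ represent the $\Gamma$-orbits of blocks, with
$o\in b_{1}$, and let $m$ be the number of vertices in
$b_{1}\cup\cdots\cup b_{k}$. Write $|\gamma|_{\Gamma}$ for a word length on
$\Gamma$. The map sending the vertices of $\gamma b_{i}$ to $\gamma$ is a
quasi-isometry from $X$ to $\Gamma$.

We recall some standard facts about nilpotent groups (see \cite{Br}). The group
$\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $N$,
which we identify with its Lie algebra by the exponential map. Write
$N=V_{1}\oplus\cdots\oplus V_{s}$, where $V_{j}\oplus\cdots\oplus V_{s}$ is the
$j$-th term of the lower central series and $V_{s}\neq0$. The projection
$\pi:N\to V_{1}$ is a homomorphism, and $Q=\sum j\dim V_{j}$. Fix a Euclidean
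norm $|\cdot|$ making the $V_{j}$ orthogonal, and set
\[
\Omega_{M}=\{x\,:\,|x|\leq M\},\qquad
\delta_{t}x=\sum_{j}t^{j}x_{j},\qquad
\|x\|=\max_{j}|x_{j}|^{1/j}.
\]
Throughout, $C$ denotes a constant which depends only on $X$ and on choices
such as these, and which may change from line to line. For $M\geq2$ we absorb
$CM^{C}$ into $M^{C}$. By a theorem of Guivarc'h \cite{Gu},
\begin{equation}
\|\gamma\|/C-C\leq|\gamma|_{\Gamma}\leq C\|\gamma\|+C.\label{eq:ballbox}
\end{equation}

For $t\geq1$ define a group law by
$x*_{t}y=\delta_{1/t}(\delta_{t}x\cdot\delta_{t}y)$. The inverse of $x$ is
$-x$. By the Campbell-Hausdorff formula, $x*_{t}y$ is a polynomial in $x$, $y$
and $1/t$. Setting $1/t=0$ gives a group law $x*y$ for which the $\delta_{t}$
are automorphisms. The Carnot group $(N,*)$ is the asymptotic cone of $X$. The
horizontal gradient $\nabla U(x)\in V_{1}^{*}$ of a function $U$ is given by
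\[
\nabla U(x)(a)=\frac{d}{d\tau}\Big|_{\tau=0}U(x*\tau a),\qquad a\in V_{1}.
\]

Let $\nu$ be Lebesgue measure on $N$. It is a Haar measure for all of these
laws, and $\delta_{t}$ multiplies it by $t^{Q}$. Choose a bounded Borel set $D$
such that the sets $\gamma D$ partition $N$, and normalize $\nu$ so that
$\nu(D)=m$. Divide each $\gamma D$ into $m$ cells $D_{v}$ of measure one,
indexed by the vertices $v\in\gamma b_{1}\cup\cdots\cup\gamma b_{k}$. The
\emph{thickening at scale $t$} of a function $g$ on $X$ is the function
\[
\widetilde{g}(x)=g(v)\quad\text{for }\delta_{t}x\in D_{v}.
\]
The thickening $\widetilde{A}$ of a set is defined in the same way. Thus
$\|\widetilde{g}\|_{1}=t^{-Q}\|g\|_{1}$ and $\nu(\widetilde{A})=t^{-Q}|A|$.

Next we extend the boundary from sets to functions. In the vertex and edge
cases respectively, let
\[
\ell_{f}(v)=\max_{w\sim v}\,(f(w)-f(v))_{+}\qquad\text{or}\qquad
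\ell_{f}(v)=\sum_{w\sim v}(f(w)-f(v))_{+},
\]
and put $\E(f)=\sum_{v}\ell_{f}(v)$. Then $\E(1_{A})=|\partial A|$. The
functional $\E$ is convex, positively homogeneous and invariant under
automorphisms, and
\begin{equation}
\E(f)=\int_{-\infty}^{\infty}|\partial\{f>\tau\}|\,d\tau,\qquad
\sum_{v\sim w}|f(v)-f(w)|\leq C\E(f).\label{eq:coarea}
\end{equation}
Both statements are checked one vertex at a time.

For $\xi\in V_{1}^{*}$ and $\chi\in\mathbb{R}^{k}$, let $f_{\xi,\chi}$ be the
function equal to $\xi(\pi\gamma)+\chi_{i}$ on $\gamma b_{i}$, and let
\[
e(\xi,\chi)=\frac{1}{m}\sum_{v\in b_{1}\cup\cdots\cup b_{k}}
\ell_{f_{\xi,\chi}}(v).
\]
This function is convex and positively homogeneous, hence Lipschitz, and it is
unchanged when a constant is added to $\chi$. Translation by $\Gamma$ changes
$f_{\xi,\chi}$ by constants, so $e(\xi,\chi)=0$ only if $f_{\xi,\chi}$ is
constant. Since $\pi\Gamma$ spans $V_{1}$, it follows that
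\begin{equation}
e(\xi,\chi)\geq(|\xi|+|\chi|)/C\qquad\text{when }\chi_{1}=0.
\label{eq:coercive}
\end{equation}

\begin{defn}
\label{def:constant}The \emph{surface tension} of $X$ is
$\sigma(\xi)=\min_{\chi}e(\xi,\chi)$, and
\[
c=\inf_{U}\frac{\int\sigma(\nabla U)\,d\nu}{\|U\|_{q}},
\]
where $U$ ranges over the nonzero, nonnegative, smooth functions of compact
support. The \emph{perimeter} $P(E)$ of a set $E\subseteq N$ of finite positive
measure is the infimum of $\liminf\int\sigma(\nabla U_{j})\,d\nu$ over
sequences of such functions with $U_{j}\to1_{E}$ in $L^{1}$.
\end{defn}

The function $\sigma$ is convex and positively homogeneous, and
$\sigma(\xi)\geq|\xi|/C$. The Sobolev inequality
$\|U\|_{q}\leq C\|\nabla U\|_{1}$ in Carnot groups \cite[Chapter IV]{VSC}
therefore gives $c>0$. By Fatou's lemma,
\begin{equation}
P(E)\geq c\,\nu(E)^{1-1/Q}.\label{eq:continuous}
\end{equation}

The following lemma will be used for both the lower and the upper bound.

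\begin{lem}
\label{lem:sampling}Let $M\geq2$ and $t\geq1$. Suppose that $U:N\to\mathbb{R}$
is $C^{2}$, that $W:N\to\mathbb{R}^{k}$ is Lipschitz, and that both are
supported in $\Omega_{M}$. Put $H=\|U\|_{C^{2}}+\Lip W$ and
$x_{\gamma}=\delta_{1/t}\gamma$, and let
\[
g=U(x_{\gamma})+\frac{1}{t}W_{i}(x_{\gamma})\quad\text{on }\gamma b_{i}.
\]
Then
\[
\|\widetilde{g}-U\|_{1}\leq\frac{M^{C}H}{t},\qquad
\Big|t^{1-Q}\E(g)-\int e(\nabla U,W)\,d\nu\Big|\leq\frac{M^{C}H}{t}.
\]
\end{lem}
\begin{proof}
A point $y\in\delta_{1/t}(\gamma D)$ has the form $x_{\gamma}*_{t}w$ with
$|w|\leq C/t$. Hence if one of $y,x_{\gamma}$ is in $\Omega_{M}$, then both are
in $\Omega_{M^{C}}$ and $|y-x_{\gamma}|\leq M^{C}/t$. In particular at most
$M^{C}t^{Q}$ of the points $x_{\gamma}$ lie in $\Omega_{M}$. Also, if $F$ is
Lipschitz and supported in $\Omega_{M}$, then the function equal to
$F(x_{\gamma})$ on each $\delta_{1/t}(\gamma D)$ is within $M^{C}\Lip(F)/t$ of
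$F$ in $L^{1}$. Taking $F=U$ and using $|W|\leq2MH$ gives the first assertion.
Integrating gives
\begin{equation}
\Big|mt^{-Q}\sum_{\gamma}F(x_{\gamma})-\int F\,d\nu\Big|
\leq\frac{M^{C}\Lip F}{t}.\label{eq:riemann}
\end{equation}

Let $\E_{\gamma}$ be the sum of $\ell_{g}(v)$ over
$v\in\gamma b_{1}\cup\cdots\cup\gamma b_{k}$. Since $\gamma$ is induced by an
automorphism, $\E_{\gamma}$ is a Lipschitz function, the same for all $\gamma$,
of the values of $g$ on the blocks $\gamma hb_{i}$, where $h$ ranges over a
fixed finite set. Both $\E_{\gamma}$ and
$e(\nabla U(x_{\gamma}),W(x_{\gamma}))$ vanish unless
$x_{\gamma}\in\Omega_{M^{C}}$. For such $\gamma$ write $x=x_{\gamma}$. We have
$x_{\gamma h}=x*_{t}\delta_{1/t}h$ and $\delta_{1/t}h=\pi h/t+O(t^{-2})$. As
$x*_{t}y$ is a polynomial in $x,y,1/t$ which equals $x$ when $y=0$,
\[
x_{\gamma h}=x*(\pi h/t)+O(M^{C}t^{-2}).
\]
By Taylor's formula, the value of $g$ on $\gamma hb_{i}$ is
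\[
U(x)+\frac{1}{t}\big(\nabla U(x)(\pi h)+W_{i}(x)\big)+O(M^{C}Ht^{-2}).
\]
The expression in parentheses is the value of $f_{\nabla U(x),W(x)}$ on
$hb_{i}$, so
\[
\E_{\gamma}=\frac{m}{t}\,e(\nabla U(x_{\gamma}),W(x_{\gamma}))
+O(M^{C}Ht^{-2}).
\]
Sum this over the at most $M^{C}t^{Q}$ relevant $\gamma$, and apply
(\ref{eq:riemann}) to $F=e(\nabla U,W)$, whose Lipschitz constant is at most
$M^{C}H$. This gives the second assertion.
\end{proof}

\section{\label{sec:lower}The isoperimetric inequality}

To apply the definition of $c$ to a finite set we must approximate its
thickening by a smooth function, without increasing the boundary. We will do
this by averaging over left translations. These need not move points a short
distance, and the next lemma controls their effect when they do.

\begin{lem}
\label{lem:poincare}Let $f$ be finitely supported and constant on blocks, and
let $f_{i}(\gamma)$ be its value on $\gamma b_{i}$. Then
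$\|f_{i}-f_{1}\|_{1}\leq C\E(f)$. Moreover, let $\rho\geq1$, and let $T$ be a
permutation of $\Gamma$ such that $|\gamma^{-1}T\gamma|_{\Gamma}\leq\rho$
whenever $f_{i}(T\gamma)\neq f_{i}(\gamma)$. Then
\[
\|f_{i}\circ T-f_{i}\|_{1}\leq C\rho\,\E(f).
\]
\end{lem}
\begin{proof}
For each $\gamma$, join $\gamma b_{1}$ to $\gamma b_{i}$ by a path of bounded
length. Every edge lies on a bounded number of these paths, so the first claim
follows from (\ref{eq:coarea}). The same argument applies to $\gamma b_{i}$ and
$\gamma hb_{i}$ when $h$ is a generator. By the triangle inequality, for all
$h\in\Gamma$,
\[
\sum_{\gamma}|f_{i}(\gamma h)-f_{i}(\gamma)|\leq C|h|_{\Gamma}\,\E(f).
\]
Set $\Delta(\gamma)=\sum_{|h|_{\Gamma}\leq2\rho}|f_{i}(\gamma h)-f_{i}(\gamma)|$.
Then $\sum_{\gamma}\Delta(\gamma)\leq C\rho^{Q+1}\E(f)$. If
$|\gamma^{-1}T\gamma|_{\Gamma}\leq\rho$, at least $\rho^{Q}/C$ elements are
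within distance $2\rho$ of both $\gamma$ and $T\gamma$, and comparing with each
of them gives
\[
|f_{i}(T\gamma)-f_{i}(\gamma)|\leq C\rho^{-Q}
\big(\Delta(\gamma)+\Delta(T\gamma)\big).
\]
It remains to sum over $\gamma$.
\end{proof}

We first treat sets of controlled diameter.

\begin{lem}
\label{lem:smoothing}There is a constant $C_{1}\geq1$ with the following
property. Let $R\geq2$, $t\geq R^{C_{1}}$ and $A\subseteq B_{8Rt}$, and put
$\alpha=t^{-Q}|A|$ and $\beta=t^{1-Q}|\partial A|$. Then there is a smooth
$U\geq0$, supported in $\Omega_{R^{C}}$, such that
$\|U\|_{C^{2}}\leq R^{C}\alpha$ and
\[
\int\sigma(\nabla U)\,d\nu\leq\beta+\frac{\alpha+\beta}{R},\qquad
\|U-1_{\widetilde{A}}\|_{1}\leq\frac{C(\alpha+\beta)}{R}.
\]
\end{lem}
\begin{proof}
The $K$-orbit of $1_{A}$ is finite. Let $f$ be its mean. Then $f$ is constant
on blocks, $\|f\|_{1}=|A|$, and $\E(f)\leq|\partial A|$ by convexity. A block
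which meets both $A$ and its complement is at bounded distance from
$\partial A$, so $\|f-1_{A}\|_{1}\leq C|\partial A|$. By (\ref{eq:ballbox}),
$x_{\gamma}\in\Omega_{R^{C}}$ whenever $f_{i}(\gamma)\neq0$.

Let $\eta=R^{-C_{0}}$, where $C_{0}>0$ is a constant to be chosen below. Let
$\phi\geq0$ be smooth and supported in $\{|x|\leq\eta\}$, with integral one and
$\|\phi\|_{C^{2}}\leq C\eta^{-\dim N-2}$. Define a probability distribution on
$\Gamma$ by
\[
p(\lambda)=Z^{-1}mt^{-Q}\phi(x_{\lambda}).
\]
By (\ref{eq:riemann}) the normalizing factor satisfies $Z\geq1/2$, provided
$C_{1}$ is large in terms of $C_{0}$. Let $g$ be the function equal to
$\sum_{\lambda}p(\lambda)f_{i}(\lambda^{-1}\gamma)$ on $\gamma b_{i}$. It is an
average of images of $f$ under automorphisms, so
\begin{equation}
\E(g)\leq|\partial A|.\label{eq:energy}
\end{equation}

We claim that $g$ is close to $1_{A}$. Suppose that $p(\lambda)>0$ and
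$f_{i}(\lambda^{-1}\gamma)\neq f_{i}(\gamma)$. Since $|x_{\lambda}|\leq1$, we
have $x_{\gamma}\in\Omega_{R^{C}}$ with $C$ independent of $C_{0}$. Now
\[
\delta_{1/t}(\gamma^{-1}\lambda^{-1}\gamma)
=(-x_{\gamma})*_{t}(-x_{\lambda})*_{t}x_{\gamma}
\]
is given by a polynomial which vanishes when $x_{\lambda}=0$, so its Euclidean
norm is at most $R^{C}\eta$. Fix $C_{0}$ so that this is at most $R^{-s}$. Then
$\|\gamma^{-1}\lambda^{-1}\gamma\|\leq t/R$, and by (\ref{eq:ballbox}) lemma
\ref{lem:poincare} applies to $T\gamma=\lambda^{-1}\gamma$ with $\rho=Ct/R$.
Averaging over $\lambda$ gives $\|g-1_{A}\|_{1}\leq Ct|\partial A|/R$, that is,
\begin{equation}
\|\widetilde{g}-1_{\widetilde{A}}\|_{1}\leq C\beta/R.\label{eq:close}
\end{equation}

The value of $g$ on $\gamma b_{i}$ is $U_{i}(x_{\gamma})$, where
\[
U_{i}(x)=Z^{-1}mt^{-Q}\sum_{\mu\in\Gamma}f_{i}(\mu)\,
\phi\big(x*_{t}(-x_{\mu})\big).
\]
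Each function $x\mapsto\phi(x*_{t}(-x_{\mu}))$ which occurs here is supported
in $\Omega_{R^{C}}$ and has $C^{2}$ norm at most $R^{C}$. Put $U=U_{1}$ and
$W_{i}=t(U_{i}-U_{1})$. Then $\|U\|_{C^{2}}\leq R^{C}\alpha$, and by lemma
\ref{lem:poincare},
\[
\Lip W_{i}\leq R^{C}t^{1-Q}\|f_{i}-f_{1}\|_{1}\leq R^{C}\beta.
\]
So $g$ has the form considered in lemma \ref{lem:sampling}, and both errors
there are at most $R^{C}(\alpha+\beta)/t$. This is at most $(\alpha+\beta)/R$
if $C_{1}$ is large enough. Since $\sigma(\nabla U)\leq e(\nabla U,W)$, the
lemma follows from (\ref{eq:energy}) and (\ref{eq:close}).
\end{proof}

We now remove the restriction on the diameter, using the standard partition of
a doubling space by balls of random radius.

\begin{lem}
\label{lem:piece}Let $R\geq2$ and $t\geq R^{C_{1}}$. Suppose that $|A|=t^{Q}$
and that $\beta=t^{1-Q}|\partial A|$ is at most $c+1$. Then there is a set
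$A'\subseteq A$ of diameter at most $4Rt$ such that
\[
t^{1-Q}|\partial A'|\leq\beta+\frac{C}{R},\qquad
\beta\left(\frac{|A'|}{|A|}\right)^{1/Q}\geq c-\frac{C}{R}.
\]
\end{lem}
\begin{proof}
Let $p_{1},p_{2},\ldots$ be a maximal set of vertices at mutual distances
greater than $Rt$. Choose an integer $r\in[Rt,2Rt]$ uniformly at random, and
let $X_{j}$ be the set of vertices $v$ for which $j$ is the first index with
$d(v,p_{j})\leq r$. These sets partition $X$. Say that an edge $vw$ is
\emph{cut} if its ends are in different parts. This can happen only if
$r=\min\{d(v,p_{j}),d(w,p_{j})\}$ for some $j$. By polynomial growth at most
$C$ of the $p_{j}$ are within distance $2Rt+1$ of $v$, so each edge is cut with
probability at most $C/(Rt)$. Fix $r$ so that at most $C|A|/(Rt)$ of the edges
meeting $A$ are cut.

Let $A_{j}=A\cap X_{j}$, $\alpha_{j}=t^{-Q}|A_{j}|$ and
$\beta_{j}=t^{1-Q}|\partial A_{j}|$. An element of $\partial A_{j}$ which lies
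within $X_{j}$ belongs to $\partial A$, and arises in this way for only one
$j$. Any other element of $\partial A_{j}$ is a cut edge meeting $A_{j}$, or an
end of one. Therefore
\[
\sum_{j}\alpha_{j}=1,\qquad\sum_{j}\beta_{j}\leq\beta+C/R.
\]

Move a nonempty $A_{j}$ into $B_{8Rt}$ by an automorphism, and let $U$ be the
function given by lemma \ref{lem:smoothing}. By H\"older's inequality and the
definition of $c$,
\[
\alpha_{j}-\|U-1_{\widetilde{A}_{j}}\|_{1}
\leq\int_{\widetilde{A}_{j}}U\,d\nu
\leq\alpha_{j}^{1/Q}\|U\|_{q}
\leq\frac{\alpha_{j}^{1/Q}}{c}\int\sigma(\nabla U)\,d\nu.
\]
As $\alpha_{j}\leq1$, this gives
\[
c\,\alpha_{j}\leq\alpha_{j}^{1/Q}\beta_{j}+C(\alpha_{j}+\beta_{j})/R.
\]
Summing over $j$ we get $c\leq\beta\max_{j}\alpha_{j}^{1/Q}+C/R$. Take $A'$ to
be the largest of the $A_{j}$.
\end{proof}

Applying the lemma to an optimal set, with $t=n^{1/Q}$ and $R=t^{1/C_{1}}$, we
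obtain

\begin{thm}
\label{thm:lower}For all large $n$,
$I(n)\geq\big(c-Cn^{-1/(QC_{1})}\big)\,n^{1-1/Q}$.
\end{thm}

\section{\label{sec:upper}Optimal sets and their shape}

Call a smooth function $U\geq0$ of compact support \emph{$\eps$-good for $E$}
if $\nu(E)=1$ and
\[
\int\sigma(\nabla U)\,d\nu\leq c+\eps,\qquad\|U-1_{E}\|_{1}\leq\eps.
\]
Call it \emph{$\eps$-good} if this holds for some $E$, and say that it has
\emph{complexity at most $M$} if it is supported in $\Omega_{M}$ and
$\|U\|_{C^{2}}\leq M$.

The previous section produces good functions from nearly optimal sets. Indeed,
if $\beta\leq c+1/R$ in lemma \ref{lem:piece} then $|A'|\geq(1-C/R)|A|$, and
applying lemma \ref{lem:smoothing} to $A'$ gives

\begin{lem}
\label{lem:set-to-function}Let $R\geq2$, $t\geq R^{C_{1}}$, $|A|=t^{Q}$ and
$|\partial A|\leq(c+1/R)t^{Q-1}$. Then $A$ has a subset $A'$ of diameter at
most $4Rt$ with $|A'|\geq(1-C/R)|A|$, and with the following property. For
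every automorphism $\psi$ with $\psi A'\subseteq B_{8Rt}$, some function of
complexity at most $R^{C}$ is $(C/R)$-good for the thickening of $\psi A$ at
scale $t$.
\end{lem}

In the other direction, good functions produce nearly optimal sets at every
large scale.

\begin{lem}
\label{lem:function-to-set}There is a constant $C_{2}$ with the following
property. Let $0<\eps\leq1/9$ and $M\geq1/\eps$, and suppose there is an
$\eps$-good function of complexity at most $M$. Then for every
$t\geq M^{C_{2}}$ there is a finite set $A$ with
\[
\big|t^{-Q}|A|-1\big|\leq2\sqrt{\eps},\qquad
t^{1-Q}|\partial A|\leq c+C\sqrt{\eps}.
\]
\end{lem}
\begin{proof}
Let $U$ be such a function, good for $E$. Fix a basis of $V_{1}^{*}$, and
consider the cubic grid of mesh $\theta\leq1$ through $0$. At each grid point
$\zeta$ choose $\chi(\zeta)$, with first coordinate zero, such that
$e(\zeta,\chi(\zeta))=\sigma(\zeta)$. By (\ref{eq:coercive}),
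$|\chi(\zeta)|\leq C|\zeta|$. Extend $\chi$ to $V_{1}^{*}$ by multilinear
interpolation in each cube. The pair $(\xi,\chi(\xi))$ is then a convex
combination of pairs $(\zeta,\chi(\zeta))$ with $|\zeta-\xi|\leq C\theta$, so
\[
e(\xi,\chi(\xi))\leq\sigma(\xi)+C\theta.
\]
Let $W=\chi\circ\nabla U$. It is supported in $\Omega_{M}$, because
$\chi(0)=0$. Taking for $\theta$ a suitable fixed power of $1/M$, we have
$\int e(\nabla U,W)\,d\nu\leq c+2\eps$ and $\Lip W\leq M^{C}$.

Let $g$ be as in lemma \ref{lem:sampling}. If $C_{2}$ is large enough, then
\[
t^{1-Q}\E(g)\leq c+3\eps,\qquad\|\widetilde{g}-1_{E}\|_{1}\leq2\eps.
\]
By (\ref{eq:coarea}) there is a level $\tau\in[\sqrt{\eps},1-\sqrt{\eps}]$ such
that $A=\{g>\tau\}$ satisfies $|\partial A|\leq\E(g)/(1-2\sqrt{\eps})$. On
$\widetilde{A}\triangle E$ we have $|\widetilde{g}-1_{E}|\geq\sqrt{\eps}$, and
therefore $\nu(\widetilde{A}\triangle E)\leq2\sqrt{\eps}$.
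\end{proof}

For the error term we need good functions whose complexity is polynomial in
$1/\eps$. Passing from the cone to the graph and back again provides these,
without any information on the regularity of optimal sets.

\begin{lem}
\label{lem:good}For $0<\eps\leq1/9$ there is an $\eps$-good function of
complexity at most $\eps^{-C}$.
\end{lem}
\begin{proof}
We first ignore the complexity. Choose a smooth $u\geq0$ of compact support
with $\int\sigma(\nabla u)\,d\nu<(c+\eps/2)\|u\|_{q}$. Let $w$ be the image
under $u$ of the measure $\sigma(\nabla u)\,d\nu$, and $w'$ its derivative,
which exists almost everywhere. By Minkowski's inequality,
\[
\int_{0}^{\max u}w'(\tau)\,d\tau\leq\int\sigma(\nabla u)\,d\nu
<(c+\eps/2)\int_{0}^{\max u}\nu(u>\tau)^{1/q}\,d\tau.
\]
Hence there is a $\tau\in(0,\max u)$ with $\nu(u=\tau)=0$ and
$w'(\tau)<(c+\eps/2)\nu(E)^{1/q}$, where $E=\{u>\tau\}$. For small $h>0$ let
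$\varphi_{h}$ be smooth and nondecreasing, equal to $0$ below $\tau-h$ and to
$1$ above $\tau+h$, with $\varphi_{h}'\leq(1+h)/(2h)$. As $h\to0$ we have
$\varphi_{h}\circ u\to1_{E}$ in $L^{1}$, and
\[
\int\sigma(\nabla(\varphi_{h}\circ u))\,d\nu
=\int\varphi_{h}'\,dw\leq w'(\tau)+o(1).
\]
Composing a function with $\delta_{1/\lambda}$ multiplies the left hand side by
$\lambda^{Q-1}$, and the measure of the corresponding set $E$ by $\lambda^{Q}$.
Rescaling $E$ to measure one, we get an $\eps$-good function for small $h$.

Since $\eps$ was arbitrary, lemma \ref{lem:function-to-set} shows that for
every $R\geq2$ there are arbitrarily large sets $A$ with
$|\partial A|\leq(c+1/R)|A|^{1-1/Q}$. Lemma \ref{lem:set-to-function} then
gives a $(C/R)$-good function of complexity at most $R^{C}$. Take $R=C/\eps$.
\end{proof}

\begin{thm}
\label{thm:main}There is a $\kappa>0$ such that
$I(n)=c\,n^{1-1/Q}+O(n^{1-1/Q-\kappa})$.
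\end{thm}
\begin{proof}
The lower bound is theorem \ref{thm:lower}. For the upper bound, let
$\kappa_{0}\in(0,1/2)$ be a small constant. Given a large $n$, define $t$ by
$t^{Q}(1+2t^{-\kappa_{0}})=n$, and put $\eps=t^{-2\kappa_{0}}$. If $\kappa_{0}$
is small enough, lemmas \ref{lem:good} and \ref{lem:function-to-set} give a set
$A$ with
\[
0\leq n-|A|\leq4t^{Q-\kappa_{0}},\qquad
|\partial A|\leq ct^{Q-1}+Ct^{Q-1-\kappa_{0}}.
\]
Add to $A$ a distant copy of an optimal set of size $n'=n-|A|$. Since
$t\leq n^{1/Q}$,
\[
I(n)\leq c\,n^{1-1/Q}+Cn^{1-(1+\kappa_{0})/Q}+I(n'),\qquad
n'\leq4n^{1-\kappa_{0}/Q}.
\]
For large $n$ we have $n'\leq n/2$, so induction gives $I(n)\leq Cn^{1-1/Q}$
for all $n$. Using this bound for $I(n')$ completes the proof.
\end{proof}

It follows that $I(n)/n\sim cn^{-1/Q}$, which gives
$\mbox{\rm F\o l}(j)\sim(cj)^{Q}$. We can also describe the nearly optimal
sets. By (\ref{eq:continuous}), the set $E$ in the next theorem has the least
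perimeter among sets of measure one.

\begin{thm}
\label{thm:shape}Suppose that $t_{n}=|A_{n}|^{1/Q}\to\infty$ and
$|\partial A_{n}|\sim I(|A_{n}|)$. After moving the $A_{n}$ by automorphisms
and passing to a subsequence, the thickening $\widetilde{A}_{n}$ at scale
$t_{n}$ satisfies $\nu(\widetilde{A}_{n}\triangle E)\to0$, for a set $E$ with
$\nu(E)=1$ and $P(E)=c$.
\end{thm}
\begin{proof}
By theorem \ref{thm:main}, lemma \ref{lem:set-to-function} applies to $A_{n}$
for each integer $R\geq2$ and all large $n$. Let $A'_{n,R}$ be the subset it
provides. Fix $R_{0}$ such that $|A'_{n,R}|>|A_{n}|/2$ for $R\geq R_{0}$, and
move $A_{n}$ so that $o\in A'_{n,R_{0}}$. For $R\geq R_{0}$ the set $A'_{n,R}$
meets $A'_{n,R_{0}}$, so it lies in $B_{8Rt_{n}}$. We thus obtain functions
$U_{n,R}$ of complexity at most $R^{C}$ which are $(C/R)$-good for
$\widetilde{A}_{n}$.

By the Arzel\`a-Ascoli theorem we may pass to a subsequence along which
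$U_{n,R}$ converges in $L^{1}$ for every $R\geq R_{0}$. Then
$1_{\widetilde{A}_{n}}$ is a Cauchy sequence in $L^{1}$, and it converges to
$1_{E}$ for a set $E$ of measure one. For each $R$ and all large $n$ the
function $U_{n,R}$ is $(C/R)$-good for $E$. Hence $P(E)\leq c$, and equality
holds by (\ref{eq:continuous}).
\end{proof}

\section{\label{sec:balls}The boundary of balls}

In this section $\partial$ is the vertex boundary. Write $a=c/Q$, and let
$A^{r}$ be the set of vertices within distance $r$ of $A$. Since
$|A^{1}|\geq|A|+I(|A|)$, theorem \ref{thm:main} gives
$|A^{1}|^{1/Q}\geq|A|^{1/Q}+a-o(1)$. Iterating, we obtain an inequality of
Brunn-Minkowski type:
\begin{equation}
|A^{r}|^{1/Q}\geq|A|^{1/Q}+(a-o(1))\,r,\label{eq:BM}
\end{equation}
where $o(1)$ tends to zero as $|A|\to\infty$, uniformly in $r$.

Suppose that balls were extremal in (\ref{eq:BM}). Then two disjoint balls
would, as they grow, keep a definite advantage in volume over a single ball. We
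will see that this is impossible when their centers differ by a central
commutator. We need the following case of a theorem from \cite{P89}:

\begin{thm*}
\emph{(Pansu)} Suppose that $F:N\to\mathbb{R}$ satisfies
$|F(x)-F(y)|\leq C\|(-x)*y\|$ for all $x,y$. Then for almost every $x$, the
functions $y\mapsto(F(x*\delta_{\eps}y)-F(x))/\eps$ converge as $\eps\to0^{+}$
to a homomorphism $(N,*)\to\mathbb{R}$.
\end{thm*}

\begin{thm}
\label{thm:balls}If $|B_{r}|\sim\omega r^{Q}$ then $c\leq Q\omega^{1/Q}$, and
the inequality is strict unless $\Gamma$ is abelian.
\end{thm}
\begin{proof}
Applying (\ref{eq:BM}) to a large ball gives $\omega^{1/Q}\geq a$. Suppose that
equality holds and that $s\geq2$. Choose a nontrivial $z\in\Gamma\cap V_{s}$.
For each of our group laws, multiplication by an element of $V_{s}$ is ordinary
addition.

For integer $t$ let
\[
f_{t}(v)=\max\{0,1-d(o,v)/t\}=\frac{1}{t}\sum_{r=0}^{t-1}1_{B_{r}}(v).
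\]
By (\ref{eq:ballbox}), the thickenings $\widetilde{f}_{t}$ at scale $t$ are
supported in a fixed bounded set, and
\[
|\widetilde{f}_{t}(x)-\widetilde{f}_{t}(y)|\leq C\|(-x)*y\|+o(1)
\]
as $t\to\infty$, uniformly for $x,y$ in a bounded set. So along a subsequence
they converge uniformly to a compactly supported $F$ to which Pansu's theorem
applies. Every homomorphism $(N,*)\to\mathbb{R}$ vanishes on $V_{s}$, and
dominated convergence gives
\begin{equation}
\int|F(x-\eps^{s}z)-F(x)|\,d\nu(x)=o(\eps)\qquad\text{as }\eps\to0^{+}.
\label{eq:vertical}
\end{equation}

Now fix a small $\eps>0$ and let $t\to\infty$ along the subsequence. Put
$j=\lfloor\eps t\rfloor$, and let $\psi$ be an automorphism inducing the
element $j^{s}z=\delta_{j}z$ of $\Gamma$. Write $B_{r}'=\psi B_{r}$ and
$f_{t}'=f_{t}\circ\psi^{-1}$. The thickening of $f_{t}'$ converges uniformly to
$F(x-\eps^{s}z)$, so the integral in (\ref{eq:vertical}) is the limit of
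\begin{equation}
t^{-Q}\|f_{t}'-f_{t}\|_{1}
=t^{-Q-1}\sum_{r=0}^{t-1}|B_{r}\triangle B_{r}'|.\label{eq:difference}
\end{equation}

By (\ref{eq:ballbox}) there is a $\theta\in(0,1/2)$, independent of $\eps$,
such that $B_{r_{0}}$ and $B_{r_{0}}'$ are disjoint for
$r_{0}=\lfloor\theta\eps t\rfloor$ and large $t$. Apply (\ref{eq:BM}) to their
union. Uniformly for $t/2\leq r<t$,
\begin{align*}
|B_{r}\cup B_{r}'|^{1/Q} & \geq2^{1/Q}ar_{0}+a(r-r_{0})-o(t)\\
 & =|B_{r}|^{1/Q}+(2^{1/Q}-1)\,a\theta\eps t-o(t),
\end{align*}
where we used $|B_{r}|^{1/Q}\sim ar$. Hence
$|B_{r}'\setminus B_{r}|\geq(\eps/C-o(1))t^{Q}$ for these $r$. The limit of
(\ref{eq:difference}) is therefore at least $\eps/C$, which contradicts
(\ref{eq:vertical}) when $\eps$ is small.
\end{proof}

If $|\partial B_{r}|\sim I(|B_{r}|)$, then theorem \ref{thm:main} gives
$|B_{r+1}|^{1/Q}-|B_{r}|^{1/Q}\to a$, so $|B_{r}|\sim(ar)^{Q}$. By theorem
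\ref{thm:balls}, $\Gamma\cong\mathbb{Z}^{Q}$. This proves the last theorem of
the introduction.

When $\Gamma$ is abelian, the Brunn-Minkowski inequality evaluates the constant
in definition \ref{def:constant} (see \cite{Ga}): it is
$Q\,\nu(\mathcal{W})^{1/Q}$, where $\mathcal{W}$ is the Wulff shape
$\{x\,:\,\xi(x)\leq\sigma(\xi)\text{ for all }\xi\}$. This recovers the
constants of \cite{Ru,BE}. In the nonabelian case our results reduce the
discrete problem to a continuous one, but they do not give the numerical value
of $c$, or show that the set $E$ in theorem \ref{thm:shape} is unique up to
translation.

\begin{example*}
Let $X$ be the Cayley graph of a torsion-free nilpotent group $\Gamma$ with
respect to a finite symmetric generating set $S$. Then $k=m=1$, and the surface
tensions for vertex and edge boundary are
\[
\sigma(\xi)=\max_{h\in S}\xi(\pi h)\qquad\text{and}\qquad
\sigma(\xi)=\frac{1}{2}\sum_{h\in S}|\xi(\pi h)|.
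\]
So $c$ depends on the generators only through their images in $V_{1}$, counted
with multiplicity. For the Heisenberg group with its standard generators $Q=4$,
and the least vertex boundary of $n$ elements is asymptotic to $cn^{3/4}$,
where
\[
c=\inf_{U}\frac{1}{\|U\|_{4/3}}\int_{\mathbb{R}^{3}}
\max\left\{\big|\partial_{1}U-\tfrac{x_{2}}{2}\partial_{3}U\big|,\,
\big|\partial_{2}U+\tfrac{x_{1}}{2}\partial_{3}U\big|\right\}dx.
\]
This is one of the crystalline isoperimetric problems studied in \cite{FMRS}.
Here $\omega=31/72$ (see \cite{Br}), so theorem \ref{thm:balls} gives
$c<4(31/72)^{1/4}$.
\end{example*}

\end{document}
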